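\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Sg}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathscr U}
\newcommand{\Nor}{\mathscr N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
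\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Wreath products of non-amenable groups]{Rigidity for II$_1$ factors arising from wreath products of arbitrary non-amenable icc groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be any non-amenable icc group and $\G$ any nontrivial torsion free group. We prove that every group $\La$ with $L(\La)\cong L(H\wr\G)$ surjects onto $\G$, and that the algebra of the kernel is unitarily conjugate to $L(H^{(\G)})$. If $H$ is hyperbolic, then $\La$ is moreover a wreath-like product with base $\Sg^{(\G)}$, where $L(\Sg)\ot R\cong L(H)\ot R$. Neither property (T) nor a product structure is assumed, so the results apply to $\mathbb F_2\wr\Z$ and $\mathbb F_2\wr\mathbb F_2$. The description of $\Sg$ is sharp: for every II$_1$ factor $P$ and every infinite group, the Bernoulli actions with bases $P$ and $P\ot R$ are conjugate. The main tool is a general criterion for a regular subfactor of $L(\La)$ to come from a normal subgroup of $\La$.
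\end{abstract}

\maketitle

\section{Introduction}

The left regular representation of a countable group $\G$ generates a von Neumann algebra $L(\G)$. It is a II$_1$ factor exactly when $\G$ is icc, that is, $\G$ is infinite and so are its nontrivial conjugacy classes. How much of the group survives in this algebra? For amenable icc groups only amenability does, since they all give the hyperfinite factor $R$, \cite{Co76}. At the other extreme, Popa's deformation/rigidity theory has produced \emph{$W^*$-superrigid} groups, which are determined by their algebras among all groups \cite{IPV10,BV13,CI17,CIOS21}. Property (T) alone does not force this behavior \cite{Zh26}, although a rigidity theorem for property (T) lattices has been announced in \cite{OAI26}.

Chifan and Udrea \cite{CU18} asked which of the standard constructions of group theory can be recovered from the von Neumann algebra, and they studied the wreath product $H\wr\G=H^{(\G)}\rtimes\G$. They assumed that $H$ is icc, biexact and weakly amenable with property (T), and that $\G$ is a product of two icc biexact property (T) groups. They then showed that $L(H\wr\G)\cong L(\La)$ implies $\La\cong(\Sg^{(\G)}\oplus A)\rtimes\G$ with $A$ amenable. Their proof, like those in \cite{IPV10,BV13,CDD20}, uses the rigidity of the acting group to locate its algebra and then recovers its elements by a height estimate. This approach is not available when $\G$ is, say, free or amenable. For such groups Ioana \cite{Io06} obtained rigidity results which compare two wreath products, assuming that the bases are weakly rigid, or that they are non-amenable and an acting group is amenable.

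\subsection{Statements of main results}
In this paper we compare $H\wr\G$ with an arbitrary group, without any rigidity assumption on $H$ or $\G$. We only restrict the torsion of $\G$:
\begin{enumerate}
\item[(F)] $\G$ is infinite, it has no nontrivial finite normal subgroup, and the orders of its finite subgroups are bounded.
\end{enumerate}
This holds for nontrivial torsion free groups and for icc hyperbolic groups, and it passes to finite products. Below, $u_g$ and $v_s$ denote the canonical unitaries of $L(\G)$ and $L(\La)$.

\begin{main}\label{A}
Let $H$ be a non-amenable icc group and let $\G$ satisfy {\rm(F)}. Assume that $\La$ is an \emph{arbitrary} group with $L(H\wr\G)=L(\La)$. Then there are a surjective homomorphism $\pi:\La\to\G$ and a unitary $w\in L(\La)$ such that
\[
w^*L(\ker\pi)w=L(H^{(\G)})\quad\text{and}\quad w^*v_sw\in u_{\pi(s)}L(H^{(\G)})\ \text{ for all }s\in\La.
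\]
\end{main}

For a negatively curved base we also recover the coordinate subgroups.

\begin{main}\label{B}
In Theorem \ref{A} assume in addition that $H$ is biexact and weakly amenable. Then $\ker\pi$ contains icc subgroups $\Sg_g$, $g\in\G$, with the following properties:
\begin{enumerate}
\item they generate their direct sum, and $s\Sg_gs^{-1}=\Sg_{\pi(s)g}$ for all $s\in\La$ and $g\in\G$;
\item the group $\ker\pi/\bigoplus_{g\in\G}\Sg_g$ is amenable;
\item $L(\Sg_e)$ is isomorphic either to an amplification of $L(H)$ or to $L(H)\ot R$.
\end{enumerate}
\end{main}

In the terminology of \cite{CIOS21}, $\La$ is thus a wreath-like product of $\Sg_e$ and an amenable-by-$\G$ group. The theorem applies to every icc hyperbolic group $H$, including the non-abelian free groups. Unlike in \cite{CU18}, the map $\pi$ need not split (Remark \ref{nonsplit}).

One may hope that the amenable terms in Theorem \ref{B} and in \cite{CU18} are artifacts of the proofs. The next result shows that they cannot be removed, however rigid $H$ and $\G$ are.

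\begin{main}\label{Cthm}
Let $P$ be a separable II$_1$ factor and $\G$ a countably infinite group. Then the Bernoulli actions of $\G$ with bases $P$ and $P\ot R$ are conjugate.
\end{main}

Hence $L(\Sg\wr\G)\cong L(H\wr\G)$ for \emph{every} group $\Sg$ allowed by Theorem \ref{B}(3). In particular $L(H\wr\G)\cong L((H\times A)\wr\G)$ whenever $H,A$ are icc, $A$ is amenable and $\G$ is infinite. Such a wreath product is therefore never $W^*$-superrigid: each of the uncountably many finitely generated amenable groups embeds in some $A$, while $H\wr\G$ contains only countably many of them. For amenable $\G$, cocycle conjugacy results of this type follow from Ocneanu's theorem (see \cite[Section 6]{Io06}). An orbit equivalence analogue for groups with a measurable splitting is in \cite{TW24}.

For reduced $C^*$-algebras, the bound on finite subgroups is not needed.

\begin{mcor}\label{D}
Let $H$ be a nontrivial group with trivial amenable radical and let $\G$ be an infinite group with no nontrivial finite normal subgroup. Any isomorphism $C^*_r(H\wr\G)\cong C^*_r(\La)$ extends to the von Neumann algebras, and the conclusion of Theorem \ref{A} holds. If $H$ is biexact and weakly amenable, so does the conclusion of Theorem \ref{B}.
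\end{mcor}

Theorem \ref{A} rests on a criterion which has nothing to do with wreath products. Let $\Delta(v_s)=v_s\otimes v_s$ be the comultiplication of $M=L(\La)$, \cite{PV09,IPV10}. A subalgebra $B$ comes from a subgroup exactly when $\Delta(B)\subseteq B\ot B$. Deformation/rigidity arguments, however, typically give only an intertwining $\Delta(B)\prec M\ot B$. We show that for irreducible regular subfactors this is enough.

\begin{main}\label{E}
Let $\La$ be an icc group and let $B\subseteq M=L(\La)$ be a regular subfactor with $B'\cap M=\C1$. Put $\G=\Nor_M(B)/\U(B)$ and choose representatives $u_g\in\Nor_M(B)$, $g\in\G$. Assume that $\G$ has no nontrivial finite normal subgroup and that either
\begin{enumerate}
\item[a)] the orders of the finite subgroups of $\G$ are bounded, or
\item[b)] $\La$ has no nontrivial locally finite normal subgroup.
\end{enumerate}
If $\Delta(B)\prec_{M\ot M}M\ot B$, then there are a surjective homomorphism $\pi:\La\to\G$ and $w\in\U(M)$ such that $w^*L(\ker\pi)w=B$ and $w^*v_sw\in u_{\pi(s)}B$ for all $s\in\La$.
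\end{main}

This applies to many other extensions. A normal subgroup $G_0\lhd G$ is called \emph{relatively icc} if every nontrivial element of $G$ has infinitely many $G_0$-conjugates.

\begin{mcor}\label{Fcor}
Let $G_0\lhd G$ be relatively icc and assume that $\G=G/G_0$ satisfies {\rm(F)}. Suppose that either
\begin{enumerate}
\item $(G,G_0)$ has relative property (T) and $\G$ has the Haagerup property, or
\item $G_0$ is amenable and $\G$ is non-amenable, biexact and weakly amenable.
\end{enumerate}
Then every group $\La$ with $L(G)=L(\La)$ has a normal subgroup $\La_0$ such that $\La/\La_0\cong\G$ and $L(\La_0)$ is unitarily conjugate to $L(G_0)$. Moreover, if $G_0$ is strongly $W^*$-superrigid then so is $G$.
\end{mcor}

Here $G$ is \emph{strongly $W^*$-superrigid} if $L(G)=L(\La)$ implies that $\mathbb TG$ and $\mathbb T\La$ are unitarily conjugate. Examples with property (T) are given in \cite{CIOS21}. Case (2) extends Theorem \ref{A} to amenable icc bases when $\G$ is icc hyperbolic. We do not know whether it extends to such bases for all non-amenable $\G$ satisfying (F), or whether the bound on finite subgroups can be dropped from it.

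\section{Preliminaries}

\subsection{Notations}
Groups are countable and, ultrapowers aside, algebras and bimodules are separable. Inclusions are unital unless stated otherwise. For a tracial von Neumann algebra $(M,\tau)$ we write $\U(M)$ for its unitary group, $\mathcal Z(M)$ for its center, $(M)_c$ for its ball of radius $c$, and $\hat x$ for the vector of $L^2(M)$ defined by $x\in M$. A subalgebra $N$ is \emph{regular} if its normalizer $\Nor_M(N)$ generates $M$. The basic construction $\langle M,e_N\rangle=(JNJ)'$ carries the trace $\Tr(xe_Ny)=\tau(xy)$.

If $M=L(\La)$, we put $x_s=\tau(v_s^*x)$. We use two elementary facts from \cite[Section 7]{IPV10}. First, $\Delta(M)'\cap(M\ot M)=\C1$ when $\La$ is icc. Second, the $\Delta(M)$-$(M\otimes1)$ bimodule $L^2(M\ot M)$ is coarse, and so
\begin{equation}\label{coarse}
{}_{\Delta(M)}L^2(\langle M\ot M,e_{M\otimes1}\rangle)_{\Delta(M)}\ \text{ embeds in a multiple of the coarse bimodule.}
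\end{equation}

\subsection{Popa's intertwining techniques}

\begin{theorem}[\cite{Po03}]\label{popa}
Let $A\subseteq pMp$ and $N\subseteq qMq$, and let $\mathcal G\subseteq\U(A)$ be a group generating $A$. The following are equivalent:
\begin{enumerate}
\item there are a projection $f\in M_n(N)$, a unital normal $*$-homomorphism $\theta:A\to fM_n(N)f$ and a partial isometry $0\ne y\in pM_{1,n}(M)f$ with $ay=y\theta(a)$ for all $a\in A$;
\item no sequence $w_n\in\mathcal G$ satisfies $\|E_N(x^*w_ny)\|_2\to0$ for all $x,y\in pMq$.
\end{enumerate}
If $p=q=1$, they hold if and only if $A'\cap\langle M,e_N\rangle$ contains a nonzero projection of finite trace.
\end{theorem}

We then write $A\prec_MN$. We write $A\prec^s_MN$ if $Az\prec_MN$ for all nonzero projections $z\in\mathcal Z(A'\cap pMp)$. By \cite[Lemma 3.5]{Va07},
\begin{equation}\label{comm}
A\prec_MN\quad\Longrightarrow\quad N'\cap qMq\prec_MA'\cap pMp.
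\end{equation}

\subsection{Tight sets}
Let $N\subseteq M$. We call a norm bounded set $X\subseteq M$ \emph{tight over $N$} if for every $\eps>0$ there is a finite trace projection $p\in\langle M,e_N\rangle$ with $\|(1-p)\hat x\|_2\le\eps$ for all $x\in X$. The inequality $\|T\hat x\|_2\le\|T\|_{2,\Tr}\|x\|$ and the density of the span of $Me_NM$ in $L^2(\langle M,e_N\rangle)$ have the following consequences.
\begin{enumerate}
\item[(T1)] If $p_n\nearrow1$ are projections in $\langle M,e_N\rangle$, then $p_n\hat x\to\hat x$ uniformly on tight sets. In particular, for a subgroup $C\le\La$, tightness over $L(C)$ means being uniformly concentrated on finitely many left cosets of $C$.
\item[(T2)] Let $\mathcal G\subseteq\U(M)$ be a group generating $M$. Then $X$ is tight if and only if for every $\eps>0$ there are $u_1,\dots,u_n\in\mathcal G$ and $c>0$ such that each $x\in X$ is within $\eps$ of $\sum_iu_i(N)_c$ in $\|\cdot\|_2$.
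\item[(T3)] If $(x_n)$ is norm bounded and $\|E_N(yx_n)\|_2\to0$ for all $y\in M$, then $p\hat x_n\to0$ for every finite trace projection $p\in\langle M,e_N\rangle$.
\end{enumerate}

\begin{lem}\label{tight}
Let $A,N\subseteq M$, and let tightness refer to $N$.
\begin{enumerate}
\item If $N$ is regular and $X,Y$ are tight, then $X^*$ and $XY$ are tight. If $A$ is regular and $(A)_1,X$ are tight, then $(A)_1X$ is tight.
\item If a group $\mathcal G\subseteq\U(A)$ generates $A$ and $\mathcal Gz$ is tight for a nonzero projection $z\in A'\cap M$, then $Az\prec_MN$.
\item Let $z(A,N)$ be the supremum of the finite trace projections of $A'\cap\langle M,e_N\rangle$. It commutes with $\Nor_M(A)$, and $(A)_1x$ is tight whenever $z(A,N)\hat x=\hat x$. If $N$ is regular, then $z(A,N)\in M$.
\item If $N$ is regular, $\Nor_M(A)'\cap M=\C1$ and $A\prec_MN$, then $(A)_1$ is tight and $A\prec_M^sN$.
\item If $(A)_1$ is tight, then $z(N'\cap M)z\prec_MA'\cap M$ for every nonzero projection $z\in N'\cap M$.
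\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply (T2) with $\mathcal G=\Nor_M(N)$, respectively $\mathcal G=\Nor_M(A)$. In a product $xy$, approximate $x$ first and then $y$. Part (2) follows from (T3) and Theorem \ref{popa}.

Conjugation by $\Nor_M(A)$ and by $J\Nor_M(N)J$ preserves both $A'\cap\langle M,e_N\rangle$ and $\Tr$, so it fixes $z(A,N)$. Also $(1-p)a\hat x=a(1-p)\hat x$ if $a\in A$ and $p\in A'$. This proves (3). In (4) we get $z(A,N)=1$, and we conclude by (3) and (2).

By \eqref{comm}, for (5) it suffices to show that $A\prec_MNz$. Otherwise there are $w_n\in\U(A)$ such that $E_N(yw_nz)=E_N(E_{Nz}(zyw_nz))\to0$ in $\|\cdot\|_2$ for all $y\in M$. Then (T3) and the tightness of $\{w_n\}$ give $\tau(z)=\langle w_nz,w_n\rangle\to0$, a contradiction.
\end{proof}

\subsection{Relative amenability}
Following \cite{OP07}, $A\subseteq pMp$ is \emph{amenable relative to} $N\subseteq M$ if there is an $A$-central positive functional on $p\langle M,e_N\rangle p$ which restricts to $\tau$ on $pMp$. We need the following known facts.
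\begin{enumerate}
\item[(R1)] This holds if and only if the $M$-$A$ bimodule $L^2(Mp)$ is weakly contained in $L^2(M)\otimes_NL^2(Mp)$, \cite[Proposition 2.4]{PV11}.
\item[(R2)] If $\langle M,e_N\rangle$ has a nonzero $A$-central positive functional which is normal on $M$, where $A\subseteq M$, then $Az$ is amenable relative to $N$ for some nonzero projection $z\in\mathcal Z(A'\cap M)$; see \cite[Theorem 2.1]{OP07} and \cite[Lemma 2.6]{DHI16}.
\item[(R3)] Amenability relative to $N$ follows from $A\prec^s_MN$, and it passes to closures of increasing unions, \cite[Lemmas 2.6 and 2.7]{DHI16}.
\item[(R4)] If $A$ is amenable relative to two regular subalgebras $N_1,N_2$ and $[e_{N_1},e_{N_2}]=0$, then $A$ is amenable relative to $N_1\cap N_2$, \cite[Proposition 2.7]{PV11}.
\end{enumerate}

\begin{theorem}[{\cite[Theorem 1.4]{PV12}}]\label{pv}
Let $H$ be biexact and weakly amenable and let $D$ be tracial. If $A\subseteq D\ot L(H)$ is amenable, then either $A\prec D$ or the normalizer of $A$ generates an algebra which is amenable relative to $D$. Consequently, if $A_1,A_2\subseteq D\ot L(H)$ commute, then either $A_1\prec D$ or $A_2$ is amenable relative to $D$.
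\end{theorem}

The consequence holds because an algebra $A_1\nprec D$ has an abelian subalgebra $A\nprec D$, \cite[Corollary F.14]{BO08}.

\section{Proof of Theorem \ref{E}}

We will complete $\La$ to a locally compact group acting on a subalgebra of $\langle M,e_B\rangle$, and then show that this subalgebra is a copy of $\ell^\infty(\G)$. The strategy is inspired by Furman's construction of homomorphisms from measure equivalence couplings \cite{Fu99}, and by the noncommutative fundamental domains of \cite{IPR19}. Lemmas \ref{bounded} and \ref{central} take over the role usually played by Ioana's ultrapower technique \cite{Io11}.

\begin{notation}\label{notS}
Let $\La$ be icc and let $N\subseteq M=L(\La)$ be regular. Denote by $\cS_N$ the family of sets $S\subseteq\La$ such that $\{v_s\mid s\in S\}$ is tight over $N$. It contains the finite sets and is closed under subsets, finite unions, products and inverses, by Lemma \ref{tight}(1).

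A vector $\xi$ in a unitary representation of $\La$ is \emph{$N$-compact} if $S\cdot\xi$ is totally bounded for every $S\in\cS_N$. These vectors form a closed invariant subspace. We let $\La$ act on any $M$-bimodule by $\xi\mapsto v_s\xi v_s^*$. The $N$-compact vectors of $L^2(M)$ then form the space $\ell^2(\Om_N)$, where $\Om_N$ is the normal subgroup
\[
\Om_N=\big\{r\in\La\ \big|\ \{srs^{-1}\mid s\in S\}\text{ is finite for every }S\in\cS_N\big\}.
\]
\end{notation}

\begin{lem}\label{bounded}
Assume Notation \ref{notS}. Let $A\subseteq M$ be regular, with $\Delta(A)\prec M\ot N$. Then:
\begin{enumerate}
\item for every $\eps>0$ there is $S\in\cS_N$ such that $\sum_{s\notin S}|a_s|^2\le\eps$ for all $a\in(A)_1$;
\item $\cS_A\subseteq\cS_N$;
\item $\{s\in\La\mid|\langle v_s\xi v_s^*,\eta\rangle|>c\}\in\cS_N$ for all $\xi,\eta\in L^2(\langle M,e_A\rangle)$ and $c>0$.
\end{enumerate}
\end{lem}

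\begin{proof}
Choose finite trace projections $p_n\nearrow1$ in $\langle M,e_N\rangle$ and put $f_n(s)=\|(1-p_n)\hat v_s\|_2^2$. Then $S\in\cS_N$ if and only if $f_n\to0$ uniformly on $S$. Let $x,y\in(M)_1$. By Lemma \ref{tight}(4) and (1), the set $\Delta(x^*(A)_1y^*)$ is tight over $M\ot N$. Applying (T1) to $1\otimes p_n$ we get
\begin{equation}\label{unif}
\lim_n\ \sup_{a\in(A)_1}\ \sum_{s\in\La}|(x^*ay^*)_s|^2f_n(s)=0.
\end{equation}
For (1), take $x=y=1$ and choose $n_k$ for which the supremum is at most $4^{-k}\eps$. The set $S=\{s\mid f_{n_k}(s)\le2^{-k}\text{ for all }k\ge1\}$ has the required property.

For $a=E_A(xv_sy)$ we have $(x^*ay^*)_s=\|E_A(xv_sy)\|_2^2$. Keeping only the term $s$ in \eqref{unif} therefore shows that
\begin{equation}\label{zeroone}
\{s\in\La\mid\|E_A(xv_sy)\|_2\ge c\}\in\cS_N\quad\text{for all }x,y\in M\text{ and }c>0.
\end{equation}
Approximating by elements of the span of $Me_AM$, we see that each member of $\cS_A$, and each set in (3), is covered by finitely many sets of the form \eqref{zeroone}.
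\end{proof}

\begin{lem}\label{central}
Assume Notation \ref{notS} and let $\cH$ be an $M$-bimodule. Suppose that $\xi=\sum_{r\in\La}v_r\otimes\xi_rv_r\in L^2(M)\otimes\cH$ satisfies $\Delta(b)\xi=\xi\Delta(b)$ for all $b\in N$. Then every $\xi_r\in\cH$ is $N$-compact.
\end{lem}

\begin{proof}
The density $h$ of the functional $x\mapsto\langle\Delta(x)\xi,\xi\rangle$ commutes with $N$. The vectors $\Delta(1_{[0,k]}(h))\xi$ satisfy the hypothesis and converge to $\xi$. So after rescaling we may assume that $\|\Delta(x)\xi\|\le\|x\|_2$ for all $x\in M$.

Let $F_m\searrow0$ be projections of finite corank on $\cH$, and put $\tilde F_m(v_r\otimes\eta v_r)=v_r\otimes(F_m\eta)v_r$. The projections $\tilde F_m$ decrease to $0$ and commute with the right action of $\Delta(M)$. Let $S\in\cS_N$ and $\eps>0$. By (T2) there are unitaries $u_1,\dots,u_n$ and $c>0$ such that each $v_s$, $s\in S$, is within $\eps$ of a sum $\sum_iu_ib_i$ with $b_i\in(N)_c$. Since $\Delta(u_ib_i)\xi=\Delta(u_i)\xi\Delta(b_i)$, we get
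\[
\|F_m(v_s\xi_rv_s^*)\|\le\|\tilde F_m\Delta(v_s)\xi\|\le\eps+c\sum_{i=1}^n\|\tilde F_m\Delta(u_i)\xi\|\quad\text{for all }s\in S.
\]
Thus $F_m\to0$ uniformly on $\{v_s\xi_rv_s^*\mid s\in S\}$, and this set is totally bounded.
\end{proof}

\begin{notation}\label{notM}
Let $B\subseteq M$ be an irreducible regular subfactor, with $\G$ and $u_g$ as in Theorem \ref{E}, so that $L^2(M)=\bigoplus_gu_gL^2(B)$. The factor $\cM=\langle M,e_B\rangle$ carries two commuting trace preserving actions: $\alpha_s=\Ad v_s$ of $\La$, and $\rho_g=\Ad(Ju_gJ)$ of $\G$. Their fixed point algebras are $J(B'\cap M)J=\C1$ and $M$, respectively. We have $\rho_g(e_B)=u_g^*e_Bu_g$, and these projections sum to $1$.
\end{notation}

\begin{lem}\label{blocks}
Let $\cY_0\subseteq\cM$ be a $\rho$-invariant von Neumann subalgebra on which $\Tr$ is semifinite, and let $z$ be a minimal projection of $\cY_0\cap M$. Then $z\cY_0z$ is a direct sum of matrix algebras $M_n(\C)$, permuted transitively by $\G$. The stabilizer $K$ of a summand is finite, $n\le|K|$, and the minimal projections of $z\cY_0z$ have trace $|K|\tau(z)/n$.
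\end{lem}

\begin{proof}
For positive $y\in z\cY_0z$, the sum $\sum_g\rho_g(y)$ is a $\rho$-invariant element of the extended positive cone of $z\cY_0z$, so it is a multiple of $z$. Evaluating at $\hat1$ gives
\begin{equation}\label{sum}
\sum_{g\in\G}\rho_g(y)=\frac{\Tr(y)}{\tau(z)}\,z.
\end{equation}
Hence every nonzero projection of $z\cY_0z$ has trace at least $\tau(z)$, and $z\cY_0z$ is a direct sum of type I factors. They are permuted transitively because $z$ is minimal.

Let $B(\cH)$ be one summand, $K$ its stabilizer, $p$ a minimal projection in it, and $\lambda=\Tr(p)/\tau(z)\in[1,\infty)$. The action of $K$ is implemented by a projective representation $\kappa$ on $\cH$, and \eqref{sum} gives
\[
\sum_{k\in K}|\langle\xi,\kappa(k)\eta\rangle|^2=\lambda\|\xi\|^2\|\eta\|^2\quad\text{for all }\xi,\eta\in\cH.
\]
So $\kappa$ is irreducible and embeds in a twisted regular representation of $K$. The latter generates a finite von Neumann algebra, and therefore $n=\dim\cH<\infty$. Summing over an orthonormal basis of vectors $\xi$ yields $|K|=\lambda n$.
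\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
Write $\cS=\cS_B$ and $\Om=\Om_B$. Let $\mathcal I$ be the set of $B$-compact elements of $\cM\cap L^2(\cM,\Tr)$. It is a $*$-algebra, invariant under $\alpha$ and $\rho$.

We first check that $\mathcal I\ne0$. By hypothesis $L^2(M)\otimes L^2(\cM)$ contains a nonzero $\Delta(B)$-central vector. So Lemma \ref{central} gives a nonzero $B$-compact $\xi\in L^2(\cM)$, which we may take self-adjoint. Functional calculus by $f(t)=\max(-1,\min(t,1))$ is equivariant and contractive for $\|\cdot\|_{2,\Tr}$. Hence $0\ne f(\xi)\in\mathcal I$.

Let $\cY$ be the weak closure of $\mathcal I$. Its unit is $\alpha$-invariant, so it equals $1$. The trace is semifinite on $\cY$ and $\mathcal I$ is dense in $L^2(\cY)$, so all vectors of $L^2(\cY)$ are $B$-compact. Let $\GG$ be the closure of $\alpha(\La)$ in $\operatorname{Aut}(\cY,\Tr)$, viewed as a closed subgroup of the unitary group of $L^2(\cY)$. It commutes with $\rho$ and acts ergodically on $\cY$. Put $Z=\cY\cap M$, which is the fixed point algebra of $\rho$ in $\cY$.

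\begin{claim}\label{lc}
The group $\GG$ is locally compact, its matrix coefficients on $L^2(\cY)$ vanish at infinity, and $\alpha(S)$ is relatively compact for every $S\in\cS$. Moreover $Z=L(\Om)$, and $\GG$ permutes the unitaries $v_r$, $r\in\Om$, with open stabilizers.
\end{claim}

\noindent\emph{Proof of Claim \ref{lc}.} If $S\in\cS$, then both $S$ and $S^{-1}$ have totally bounded orbits on $L^2(\cY)$, so $\alpha(S)$ is relatively compact. For $c>0$ and $\xi,\eta\in L^2(\cY)$, the open set $\{x\in\GG\mid|\langle x\xi,\eta\rangle|>c\}$ lies in the closure of its intersection with $\alpha(\La)$. By Lemma \ref{bounded}(3) it is relatively compact. This proves the first sentence.

The action of $\GG$ on $Z$ is pointwise strongly continuous, hence pointwise $\|\cdot\|_2$-continuous. So the elements of $Z$ are $B$-compact in $L^2(M)$, which means $Z\subseteq L(\Om)$. Conversely, if $r\in\Om$ then $v_r\mathcal I\subseteq\mathcal I$, so $v_r\in\cY$. The last assertion holds because $\{v_r\mid r\in\Om\}$ is $\La$-invariant, closed and discrete in $L^2(M)$. $\hfill\blacksquare$
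\smallskip

For an open subgroup $V\le\GG$ put $\La_V=\{s\in\La\mid\alpha_s\in V\}$. Then $\alpha(\La_V)$ is dense in $V$ and $\La/\La_V=\GG/V$. Each $S\in\cS$ meets only finitely many left cosets of $\La_V$. It follows that $\La_V$-fixed vectors are $B$-compact, so $L(\La_V)'\cap M=Z^V$. By Lemma \ref{bounded}(1), it also follows that $(B)_1$ is tight over $L(\La_V)$. As $B'\cap M=\C1$, parts (2) and (5) of Lemma \ref{tight} give
\begin{equation}\label{atomic}
B\prec_ML(\La_V),\quad\text{and}\quad Z^V\text{ is atomic.}
\end{equation}
A finitely generated subgroup of $\Om$ is fixed pointwise by some open $V$, so by \eqref{atomic} it is finite. Thus $\Om$ is locally finite, and $\Om=\{e\}$ in case b). The next two claims will give the same conclusion in case a).

\begin{claim}\label{open}
The group $\GG$ has a compact open subgroup.
\end{claim}

\noindent\emph{Proof of Claim \ref{open}.} By the Gleason--Yamabe theorem \cite{Ta14}, there are an open subgroup $V\le\GG$ and a compact normal subgroup $W\lhd V$ such that $V/W$ is a connected Lie group. By connectedness $V$ preserves each $W$-orbit in $\Om$. So $\cY^W\cap M=Z^W=Z^V$, and this algebra has a minimal projection $z$ by \eqref{atomic}. Averaging over $W$ shows that $\Tr$ is semifinite on $\cY^W$. By Lemma \ref{blocks}, $z\cY^Wz$ is a direct sum of matrix algebras. The connected group $V/W$ acts on it continuously, so it fixes each minimal central projection. These projections are nonzero vectors of $L^2(\cY)$. Hence $V$ is compact by Claim \ref{lc}. $\hfill\blacksquare$

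\begin{claim}\label{gap}
Let $V\le\GG$ be a compact open subgroup. There is $c>0$ such that $\Tr(p)\ge c$ for every nonzero projection $p\in\cY^V$.
\end{claim}

\noindent\emph{Proof of Claim \ref{gap}.} Normalize the left Haar measure of $\GG$ so that $V$ has measure $1$, and let $m$ be the modular function. For $y\in\cY_+$, the element $\int_\GG x(y)\,dx$ of the extended positive cone is $\GG$-invariant. So it is a scalar $d(y)\in[0,\infty]$. This defines a faithful normal weight with $d\circ\rho_g=d$ and $d\circ x=m(x)^{-1}d$.

We show that $d$ is semifinite. Put $C=\La_V$. By \eqref{atomic} there is a nonzero finite trace projection $f\in B'\cap\langle M,e_{L(C)}\rangle$. Then $p_0=JfJ$ lies in $L(C)'\cap\cM$. If $q\in\cY^V$ is a finite trace projection, then $p_0q$ is fixed by $C$ and hence lies in $\mathcal I$. Letting $q\nearrow1$ gives $p_0\in\cY^V$. Moreover,
\[
d(p_0)=\sum_{tC\in\La/C}\langle v_tp_0v_t^*\hat1,\hat1\rangle=\sum_{tC\in\La/C}\langle f\hat v_t,\hat v_t\rangle<\infty,
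\]
since the last sum is the trace of $f$. The $\GG$-translates of $p_0$ have finite weight and their supremum is $1$. So $d$ is semifinite.

Write $d=\Tr(h\,\cdot)$, where $h$ is a nonsingular positive operator affiliated with $\cY$. By uniqueness $h$ is $\rho$-invariant, so it is affiliated with $M$, and $v_s^*hv_s=m(\alpha_s)^{-1}h$ for all $s\in\La$. The distribution of $h$ under $\tau$ is then a probability measure on $(0,\infty)$ which is invariant under multiplication by $m(\alpha_s)$. This forces $m(\alpha_s)=1$. Since $M$ is a factor, $h$ is a positive scalar. Finally, a nonzero projection $p\in\cY^V$ satisfies $\int_\GG x(p)\,dx\ge p$, so $h\Tr(p)=d(p)\ge1$. $\hfill\blacksquare$
\smallskip

Assume a), and let $k$ bound the orders of the finite subgroups of $\G$. Take $V$ and $c$ as in Claim \ref{gap}. Lemma \ref{blocks}, applied to $\cY^V$, shows that every minimal projection $z$ of $Z^V$ has $\tau(z)\ge c/k$. Since $Z^V$ is atomic, it is finite dimensional. Its dimension is the number of $V$-orbits in $\Om$, and each orbit is finite. So $\Om$ is a finite normal subgroup of the icc group $\La$, and it is trivial.

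In both cases we now have $Z=\C1$, so Lemma \ref{blocks} applies to $\cY$ with $z=1$. By ergodicity $\La$ also permutes the summands of $\cY$ transitively. As the two actions commute, all summands have the same stabilizer $K$ in $\G$. Then $K$ is finite and normal, hence trivial. Therefore $\cY$ is abelian and has a minimal projection $p$ with $\Tr(p)=1$ and $\sum_g\rho_g(p)=1$. The formula $\alpha_s(p)=\rho_{\pi(s)^{-1}}(p)$ defines a surjective homomorphism $\pi:\La\to\G$.

Choose $a\in\cM$ with $a^*a=e_B$ and $aa^*=p$. Then $w=\sum_g\rho_g(a)$ is a $\rho$-invariant unitary, so $w\in M$, and $we_Bw^*=p$. We obtain
\[
(w^*v_sw)e_B(w^*v_sw)^*=\rho_{\pi(s)^{-1}}(e_B)=u_{\pi(s)}e_Bu_{\pi(s)}^*.
\]
Since $\{e_B\}'\cap M=B$, this gives $w^*v_sw\in u_{\pi(s)}B$. The elements $w^*v_sw$ form an orthonormal basis of $L^2(M)$, so $w^*L(\ker\pi)w=B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Fcor}]
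The subfactor $B=L(G_0)$ of $M=L(G)$ is regular and irreducible, and $\Nor_M(B)/\U(B)=\G$. We check that $\Delta(B)\prec M\ot B$.

In case (1), let $\Phi_n$ be the multipliers of $M$ given by normalized positive definite functions $\varphi_n\in c_0(\G)$ with $\varphi_n\to1$. The functions $g\mapsto\langle(\mathrm{id}\otimes\Phi_n)\Delta(u_g),\Delta(u_g)\rangle$ on $G$ are positive definite and tend to $1$ pointwise, hence uniformly on $G_0$. Since $\varphi_n\in c_0(\G)$, the set $\{\Delta(u_g)\mid g\in G_0\}$ is tight over $M\ot B$, and Lemma \ref{tight}(2) applies.

In case (2), define $\delta:M\to M\ot L(\G)$ by $\delta(u_g)=u_g\otimes u_{gG_0}$, and put $\theta=(\mathrm{id}\otimes\delta)\Delta$. If $\Delta(B)\nprec M\ot B$, then Theorem \ref{popa}(2) gives $\theta(B)\nprec M\ot M\otimes1$. By Theorem \ref{pv} there is a $\theta(M)$-central state on $M\ot M\ot B(\ell^2\G)$ extending the trace. Its restriction to the last two tensor factors is $\Ad\delta(v_s)$-invariant and extends the trace, so it is $\delta(M)$-central. Restricting further to $\ell^\infty(\G)$ gives an invariant mean, a contradiction.

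Theorem \ref{E} now gives $\La_0$. If $G_0$ is strongly $W^*$-superrigid, we may assume after conjugation that $\mathbb TG_0=\mathbb T\La_0$. Each $v_s$ then normalizes $\mathbb TG_0$ and induces an automorphism $\phi$ of $G_0$. If $g,g'\in G$ lie in the Fourier support of $v_s$, they have finite orbits under the action $x\mapsto\phi(n)xn^{-1}$ of $G_0$. So $g^{-1}g'$ has finitely many $G_0$-conjugates, and $g=g'$. Hence $\mathbb T\La\subseteq\mathbb TG$. Equality holds because both groups give orthonormal bases.
\end{proof}

\section{Proof of Theorem \ref{A}}

It remains to verify the intertwining hypothesis of Theorem \ref{E}. We use Ioana's deformation \cite{Io06} and Popa's spectral gap argument \cite{Po08}. Spectral gap says nothing about algebras which are amenable relative to the base, and Proposition \ref{solid} deals with that case.

\begin{notation}\label{notW}
Let $H$ be non-amenable and icc, let $\G$ be infinite, and assume $M=L(H\wr\G)=L(\La)$. For $F\subseteq\G$ put $P_F=L(H^{(F)})$. Write $B=P_\G$, $P_g=P_{\{g\}}$ and $Q_g=P_{\G\setminus\{g\}}$. Put $\cL=M\ot M$, $\cB=M\ot B$ and $\cD=M\otimes1$. We view $\cL$ as $\cB\rtimes\G$ and write $u_g$ also for $1\otimes u_g$.
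\end{notation}

\begin{prop}\label{solid}
Let $A_1,A_2\subseteq\cL$ commute, and let $z$ be a nonzero projection commuting with both. Assume that $A_1\nprec_\cL\cB$ and that $A_2z$ is amenable relative to $\cB$. Then the $A_2$-bimodule $L^2(A_2z)$ is weakly contained in $L^2(\cL)\otimes_\cD L^2(\cL)$.
\end{prop}

\begin{proof}
Choose $w_n\in\U(A_1)$ with $\|E_\cB(xw_ny)\|_2\to0$ for all $x,y\in\cL$. Let $w=(w_n)$ in an ultrapower $\cL^\omega$, and let $\cK\subseteq L^2(\cL^\omega)$ be the closed span of $\cL w\cL$. We first show that, as a $\cB$-bimodule, $\cK$ is weakly contained in $\cK_0=L^2(\cB)\otimes_\cD L^2(\cB)$.

Let $F\subseteq\G$ be finite and let $E_F$ be the expectation onto $\cB_F=M\ot P_F$. If $g\notin FF^{-1}$, then $gF\cap F=\emptyset$, so the $\cB_F$-bimodule $L^2(\cB)u_g$ is a multiple of $L^2(\cB_F)\otimes_\cD L^2(\cB_F)$. Inducing it on both sides to $\cB$ gives a multiple of $\cK_0$. Hence, for $\xi\in\bigoplus_{g\notin FF^{-1}}L^2(\cB)u_g$ and finitely many $a_i,b_i\in\cB$,
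\begin{equation}\label{wc}
\Big|\sum_i\langle E_F(a_i)\xi E_F(b_i),\xi\rangle\Big|\le\Big\|\sum_ia_i\otimes b_i^{\rm op}\Big\|_{B(\cK_0)}\|\xi\|_2^2.
\end{equation}
If $\xi=(\xi_n)$ lies in the span of $\cL w\cL$, each Fourier coefficient of $\xi_n$ over $\cB$ tends to $0$ in $\|\cdot\|_2$. So \eqref{wc} holds for this $\xi$ and every $F$. Letting $F\nearrow\G$ proves the weak containment.

Now apply (R1) on both sides of $\cK$. Writing $\subset_w$ for weak containment of $A_2$-bimodules, we get
\[
z\cK z\ \subset_w\ L^2(z\cL)\otimes_\cB\cK\otimes_\cB L^2(\cL z)\ \subset_w\ L^2(z\cL)\otimes_\cD L^2(\cL z).
\]
The $A_2$-central vector $zw\in z\cK z$ generates a copy of $L^2(A_2z)$.
\end{proof}

We recall the deformation from \cite[Section 2]{Io06}; see also \cite[Section 4]{IPV10}. Put $\tilde P=L(H)*L(\Z)$, $\tilde M=\tilde P^{\bar\otimes\G}\rtimes\G$ and $\tilde\cL=M\ot\tilde M$. There is a continuous one-parameter group $\beta_t$ of trace preserving automorphisms of $\tilde M$ such that
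\begin{equation}\label{mult}
E_M(\beta_t(u_fu_g))=r_t^{|\operatorname{supp}f|}u_fu_g\quad\text{for }f\in H^{(\G)},\ g\in\G,\quad\text{where }r_t=\Big(\frac{\sin\pi t}{\pi t}\Big)^2.
\end{equation}
We write $\beta_t$ also for $\mathrm{id}\otimes\beta_t$. By \eqref{mult},
\begin{equation}\label{trans}
\|\beta_t(x)-x\|_2^2\le2\|\beta_t(x)-E_\cL(\beta_t(x))\|_2^2\quad\text{for all }x\in\cL.
\end{equation}
Call $A\subseteq\cL$ \emph{rigid} if $\beta_t\to\mathrm{id}$ uniformly on $(A)_1$ in $\|\cdot\|_2$ as $t\to0$. The next lemma is a version of standard arguments; compare \cite{Po08,Io06,dSHHS}.

\begin{lem}\label{deform}
Let $A\subseteq\cL$.
\begin{enumerate}
\item If $A'\cap\cL$ is not rigid, then $Az$ is amenable relative to $\cB$ for some nonzero projection $z\in\mathcal Z(A'\cap\cL)$.
\item If $A$ is rigid and $A\nprec_\cL\cB$, then $\Nor_\cL(A)''$ is rigid.
\end{enumerate}
\end{lem}

\begin{proof}
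We have $\cH=L^2(\tilde\cL)\ominus L^2(\cL)=\bigoplus_F\cH_F$, where $F$ runs over the nonempty finite subsets of $\G$. Here $\cH_F$ is spanned by the vectors $y\otimes xu_g$ in which $x$ has entries in $\tilde P\ominus L(H)$ on $F$ and in $L(H)$ off $F$. Each $\cH_F$ is a $\cB$-$\cL$ bimodule and $u_g\cH_F=\cH_{gF}$. So the formula
\[
U\xi=|F|^{-1/2}\sum_{g\in F}u_g\otimes_\cB u_g^*\xi,\qquad\xi\in\cH_F,
\]
defines an $\cL$-bimodular isometry $U:\cH\to L^2(\cL)\otimes_\cB\cH$. For $\xi\in\cH$, let $\varphi_\xi(T)=\langle(T\otimes1)U\xi,U\xi\rangle$. This is a normal positive functional on $\langle\cL,e_\cB\rangle$.

(1) By \eqref{trans} there are $t_n\to0$ and $x_n\in(A'\cap\cL)_1$ such that the elements $\xi_n=\beta_{t_n}(x_n)-E_\cL(\beta_{t_n}(x_n))$ satisfy $\inf_n\|\xi_n\|_2>0$. We have $\|\xi_n\|\le2$, and $\|[a,\xi_n]\|_2\le2\|\beta_{t_n}(a)-a\|_2\to0$ for $a\in A$. A weak$^*$ limit point of $(\varphi_{\xi_n})$ is thus nonzero, $A$-central and dominated by $4\tau$ on $\cL$. Now use (R2).

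(2) If $0\ne\xi\in\cH$ were $A$-central, a spectral projection of the density of $\varphi_\xi$ would give $A\prec_\cL\cB$. So $A'\cap\tilde\cL\subseteq\cL$. Let $y_t$ be the element of least $\|\cdot\|_2$-norm in the closed convex hull of $\{a\beta_t(a)^*\mid a\in\U(A)\}$. Then $\|y_t\|\le1$, $\|y_t-1\|_2\to0$, and $ay_t=y_t\beta_t(a)$ for $a\in A$. For $u\in\Nor_\cL(A)$ the element $u^*y_t\beta_t(u)y_t^*$ commutes with $A$, so it lies in $\cL$. Thus $y_t\beta_t(x)y_t^*\in\cL$ for all $x\in\Nor_\cL(A)''$. It follows that $\|\beta_t(x)-E_\cL(\beta_t(x))\|_2\le2\|x\|\|y_t-1\|_2$, and \eqref{trans} finishes the proof.
\end{proof}

\begin{prop}\label{locate}
Assume Notation \ref{notW}. Then $\Delta(B)\prec_\cL\cB$.
\end{prop}

\begin{proof}
Suppose first that $\Delta(Q_e)\nprec\cB$. If $\Delta(Q_e)$ were not rigid, Lemma \ref{deform}(1) would give a nonzero $z\in\mathcal Z(\Delta(P_e)'\cap\cL)$ with $\Delta(P_e)z$ amenable relative to $\cB$. Then Proposition \ref{solid} and \eqref{coarse} would make the factor $P_e$ amenable, which it is not. So $\Delta(Q_e)$ is rigid.

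As $Q_e\subseteq B$ and $B\subseteq M$ are regular, two applications of Lemma \ref{deform}(2) show that $\Delta(M)$ is rigid. In particular $\sup_{s\in\La}\|\beta_t(v_s)-v_s\|_2\to0$. Averaging over the group $\{v_s\}$ as above gives contractions $y_t\in\tilde M$ with $\|y_t-1\|_2\to0$ and $xy_t=y_t\beta_t(x)$ for all $x\in M$. Hence $\beta_t\to\mathrm{id}$ uniformly on $(M)_1$, contradicting \eqref{mult}.

Therefore $\Delta(Q_e)\prec\cB$. By Lemma \ref{tight}(3), the projections $z_g=z(\Delta(Q_g),\cB)$ lie in $\mathcal Z(\Delta(B)'\cap\cL)$. They are conjugate under the unitaries $\Delta(u_g)$, so they have the same nonzero trace. Since $\G$ is infinite, $z=z_gz_h\ne0$ for some $g\ne h$. As $P_g\subseteq Q_h$, both $\Delta(\U(P_g))z$ and $\Delta(\U(Q_g))z$ are tight over $\cB$, and so is their product. The group $\U(P_g)\U(Q_g)$ generates $B$, so Lemma \ref{tight}(2) gives $\Delta(B)\prec\cB$.
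\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Since $H$ is icc, $H^{(\G)}$ is relatively icc in $H\wr\G$. So $B$ is an irreducible regular subfactor with $\Nor_M(B)/\U(B)=\G$. Apply Proposition \ref{locate} and Theorem \ref{E}.
\end{proof}

\section{Proof of Theorem \ref{B}}

The first step follows the pattern of \cite{CdSS16} and \cite[Section 3]{CU18}. The coordinate subgroups will then be the canonical groups $\Om_N$ of Notation \ref{notS}, and this is what allows us to avoid property (T).

\begin{notation}
Keep Notation \ref{notW}, with $H$ biexact and weakly amenable. By Theorem \ref{A} we may assume that $B=L(\La_0)$, where $\La_0=\ker\pi$, and that $v_s\in u_{\pi(s)}B$. The group $\La_0$ is icc, because $B$ is a factor. From now on we work inside $B$ and $B\ot B$, and apply Notation \ref{notS} to the regular subalgebras $Q_g\subseteq L(\La_0)$. Put $\cS_g=\cS_{Q_g}$ and $\Sg_g=\Om_{Q_g}\lhd\La_0$.
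\end{notation}

For $s\in\La$, the automorphism $\Ad v_s$ of $B$ commutes with the comultiplication and carries $Q_g$ to a unitary conjugate of $Q_{\pi(s)g}$. Unitarily conjugate regular subalgebras have the same tight sets. Hence
\begin{equation}\label{equiv}
s\cS_gs^{-1}=\cS_{\pi(s)g}\quad\text{and}\quad s\Sg_gs^{-1}=\Sg_{\pi(s)g}.
\end{equation}
For the same reason, the relation $\Delta(Q_g)\prec B\ot Q_h$ depends only on $g^{-1}h$.

\begin{prop}\label{site}
For every $g\in\G$ we have $\Delta(Q_g)\prec B\ot Q_g$, and $(P_g)_1$ is tight over $L(\Sg_g)$.
\end{prop}

\begin{proof}
We claim that for some $i\in\G$, the algebra $\Delta(P_e)$ is not amenable relative to $B\ot Q_i$; compare \cite[Lemma 4.4]{Is16}. Otherwise (R4) gives, for each finite $F\subseteq\G$, a $\Delta(P_e)$-central state $\varphi_F$ on $B\ot B(L^2(P_F))\ot P_{\G\setminus F}$ extending the trace. Let $\Phi_F:B\ot B(L^2(B))\to B\ot B(L^2(P_F))\otimes1$ be the compression. It is $B\ot P_F$-bimodular and extends the expectation $E_F$ onto $B\ot P_F$. So $\varphi_F\Phi_F$ extends the trace, and the Cauchy--Schwarz inequality gives
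\[
|\varphi_F\Phi_F(aT-Ta)|\le4\|T\|\,\|a-E_F(a)\|_2\quad\text{for }a\in\Delta(P_e).
\]
A limit point as $F\nearrow\G$ shows that $\Delta(P_e)$ is amenable relative to $B\otimes1$. By \eqref{coarse} this makes $P_e$ amenable, a contradiction.

Theorem \ref{pv} now gives $\Delta(Q_e)\prec B\ot Q_i$, and hence $\Delta(Q_{i^{-1}})\prec B\ot Q_e$. By Lemma \ref{bounded}, $\cS_e\subseteq\cS_i$, and both $(Q_e)_1$ and $(Q_{i^{-1}})_1$ are uniformly concentrated on members of $\cS_i$. So their images under $\Delta$ are tight over $B\ot Q_i$. If $i\ne e$, then $P_e\subseteq Q_{i^{-1}}$, and Lemma \ref{tight} gives $\Delta(B)\prec B\ot Q_i$. Lemma \ref{bounded}(2) with $A=B$ then yields $\La_0\in\cS_i$, so $B\prec Q_i$. This is impossible since $P_i$ is diffuse. Thus $i=e$, which proves the first assertion.

Lemma \ref{central} with $\cH=L^2(B)$ shows that $\Delta(Q_g)'\cap(B\ot B)$ is contained in
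\[
\mathcal E=L(\{(r,tr)\mid r\in\La_0,\ t\in\Sg_g\}).
\]
So $1\otimes P_g\prec\mathcal E$, by \eqref{comm}. For $a,b\in\La_0$ and $x,y,w\in B$ we have
\[
\|E_{\mathcal E}((v_a\otimes x)(1\otimes w)(v_b\otimes y))\|_2=\|E_{L(\Sg_g)}(xwyv_{ab}^*)\|_2.
\]
Hence $P_g\prec_BL(\Sg_g)$ by Theorem \ref{popa}. Both algebras are regular in $B$, so Lemma \ref{tight}(4) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $C\le\La_0$ be the centralizer of a finite subset of $\Sg_g$. By the definition of $\Sg_g$, each $S\in\cS_g$ meets only finitely many left cosets of $C$. So $C$-fixed vectors are $Q_g$-compact. Using also Proposition \ref{site} and Lemma \ref{bounded}(1), we get
\begin{equation}\label{cent}
L(C)'\cap B\subseteq L(\Sg_g),\quad\text{and}\quad(Q_g)_1\text{ is tight over }L(C).
\end{equation}

(1) Let $r\in\Sg_e$ and $C=C_{\La_0}(r)$, and suppose that $(P_e)_1$ is tight over $L(C)$. By \eqref{cent} and Lemma \ref{tight}(1), the group $\U(Q_e)\U(P_e)$ is tight over $L(C)$. So $B\prec L(C)$, which means that $C$ has finite index in $\La_0$, \cite[Lemma 2.2]{CI17}. Since $\La_0$ is icc, $r=e$.

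This applies if $r\in\Sg_e\cap\Sg_g$ with $g\ne e$, by \eqref{cent} and the inclusion $P_e\subseteq Q_g$. It also applies if $C\cap\Sg_e$ has finite index in $\Sg_e$, by Proposition \ref{site}. Note that $\Sg_e$ is non-amenable, as $P_e\prec L(\Sg_e)$. By \eqref{equiv}, the normal subgroups $\Sg_g$ of $\La_0$ are therefore icc and have pairwise trivial intersections. So they commute with each other and, having trivial centers, generate their direct sum.

(2) The algebra $N=L(\bigoplus_g\Sg_g)$ is regular in $B$, and every $(P_g)_1$ is tight over it. By Lemma \ref{tight}, $P_F\prec^s_BN$ for all finite $F\subseteq\G$. By (R3), $B$ is amenable relative to $N$. Restricting a $B$-central state to $\ell^\infty(\La_0/\bigoplus_g\Sg_g)\subseteq\langle B,e_N\rangle$ gives an invariant mean.

(3) We drop the index $e$, so that $B=Q\ot P$. Write $\Sg$ as an increasing union of finitely generated subgroups $\Sg^{(k)}$. Let $C_k$ be the centralizer of $\Sg^{(k)}$ in $\La_0$, and put $D_k=L(C_k)'\cap B$. By \eqref{cent}, $L(\Sg^{(k)})\subseteq D_k\subseteq L(\Sg)$. Since $\mathcal Z(D_k'\cap B)\subseteq D_k$, Lemma \ref{tight}(5) and \eqref{cent} give $D_k\prec^s_BP$. By (R3), $L(\Sg)$ is amenable relative to $P$.

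Fix $k$ such that $\Sg^{(k)}$ is non-amenable. By (R4), $L(\Sg^{(k)})$ is not amenable relative to $Q$. So Theorem \ref{pv} gives $L(C_k)\prec_BQ$. We now argue as in \cite[Proposition 12]{OP03}. Take $\theta:L(C_k)\to fM_n(Q)f$ and $y$ as in Theorem \ref{popa}(1). Then $y^*y\in\mathcal C\ot P$, where $\mathcal C=\theta(L(C_k))'\cap fM_n(Q)f$. Comparing center valued traces, we find nonzero projections $q\in\mathcal Z(\mathcal C)$ and $p\in P$ with $q\otimes p\precsim y^*y$ in $\mathcal C\ot P$. After multiplying $y$ by a partial isometry of $\mathcal C\ot P$, we may assume $y^*y=q\otimes p$.

Then $y(q\otimes pPp)y^*\subseteq D_k\subseteq L(\Sg)$. So $y^*L(\Sg)y$ is isomorphic to a corner of the factor $L(\Sg)$, and
\[
q\otimes pPp\ \subseteq\ y^*L(\Sg)y\ \subseteq\ qM_n(Q)q\ot pPp.
\]
Since $pPp$ is a factor, Ge's splitting theorem \cite{Ge96} gives $y^*L(\Sg)y=R_0\ot pPp$ for a subfactor $R_0\subseteq qM_n(Q)q$. Let $\varphi$ be an $L(\Sg)$-central state on $\langle B,e_P\rangle=B(L^2(Q))\ot P$ extending the trace. The functional $T\mapsto\varphi(y(T\otimes p)y^*)$ on $qM_n(B(L^2(Q)))q$ is a nonzero multiple of a hypertrace for $R_0$. By \cite{Co76}, $R_0$ is a matrix algebra or $R$. As $R$ is isomorphic to all its amplifications, (3) follows.
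\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
The group $H$ is non-amenable, and it is icc because its FC-center is an amenable normal subgroup. An amenable normal subgroup of $H\wr\G$ meets $H^{(\G)}$ trivially, as one sees by projecting to the coordinates. So it centralizes $H^{(\G)}$ and is trivial. By \cite[Theorem 1.3]{BKKO14}, a reduced group $C^*$-algebra has a unique trace if and only if the amenable radical is trivial. Hence the isomorphism preserves the canonical traces and extends to the von Neumann algebras, and $\La$ has trivial amenable radical. Proposition \ref{locate} and case b) of Theorem \ref{E} give the conclusion of Theorem \ref{A}. The proof of Theorem \ref{B} used condition (F) only through that conclusion.
\end{proof}

\section{Proof of Theorem \ref{Cthm}}

Let $\sigma$ be the Bernoulli action on $B=P^{\bar\otimes\G}$, and write $x^{(g)}$ for the copy of $x\in P$ at the site $g$. We will split off a hyperfinite Bernoulli action from $\sigma$. The construction uses markers, as in finitary coding \cite{KS79}: for each $k$, every site stores a copy of $M_2(\C)$ at the first site of type $k$ that it sees.

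Choose nonzero projections $p_k\in P$, $k\ge1$, with sum $1$. For each $k$ choose unital embeddings $\iota_{k,n}:M_2(\C)\to p_kPp_k$, $n\ge1$, with pairwise commuting ranges. Enumerate $\G=\{\gamma_1,\gamma_2,\dots\}$. For $g\in\G$ and $k\ge1$ define
\begin{equation}\label{marker}
\Phi_{g,k}(y)=\sum_{n\ge1}\iota_{k,n}(y)^{(g\gamma_n)}\prod_{m<n}(1-p_k)^{(g\gamma_m)},\qquad y\in M_2(\C).
\end{equation}
The projections $p_k^{(g\gamma_n)}\prod_{m<n}(1-p_k)^{(g\gamma_m)}$ are orthogonal and sum to $1$. So $\Phi_{g,k}$ is a unital embedding, and clearly $\sigma_h\circ\Phi_{g,k}=\Phi_{hg,k}$.

The ranges of these embeddings commute pairwise. Indeed, each $\iota_{k,n}(y)$ commutes with every $p_l$. Also $\iota_{k,n}(y)^{(g\gamma_n)}$ commutes with $\iota_{k',n'}(y')^{(g'\gamma_{n'})}$ unless $k=k'$, $n=n'$ and $g\gamma_n=g'\gamma_{n'}$, which forces $(g,k)=(g',k')$. The ranges therefore generate a hyperfinite factor $R_1\subseteq B$, on which $\sigma$ acts as the Bernoulli action $\sigma^R$ with base $\bar\otimes_kM_2(\C)=R$.

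\begin{lem}\label{split}
We have $B=R_1\ot(R_1'\cap B)$.
\end{lem}

\begin{proof}
We use the usual splitting argument for central sequences of matrix algebras, as in \cite{Co75}. Let $E_{g,k}$ be the expectation onto the relative commutant of $\Phi_{g,k}(M_2(\C))$. It is the average over the unitary group of this matrix algebra. Let $x\in p_jPp_l$ be a contraction and let $h\in\G$.

If $k\notin\{j,l\}$, then $x^{(h)}$ commutes with every term of \eqref{marker}. For any $k$, if $h=g\gamma_n$ then $x^{(h)}$ commutes with the first $n-1$ terms. For unitary $y$, the sum of the remaining terms has $\|\cdot\|_2$-norm $(1-\tau(p_k))^{(n-1)/2}$. Hence
\[
\sum_{g,k}\|x^{(h)}-E_{g,k}(x^{(h)})\|_2\le2\sum_{k\in\{j,l\}}\sum_{n\ge1}(1-\tau(p_k))^{(n-1)/2}<\infty.
\]
The $E_{g,k}$ are commuting projections. For a finite set $I\subseteq\G\times\mathbb N$, the range of $\prod_{(g,k)\notin I}E_{g,k}$ is generated by $R_1'\cap B$ and the matrix algebra $\bigvee_{(g,k)\in I}\Phi_{g,k}(M_2(\C))$. By the estimate, these products applied to $x^{(h)}$ converge to $x^{(h)}$ as $I$ grows. So $x^{(h)}\in R_1\vee(R_1'\cap B)$. Such elements generate $B$. Since $R_1$ is a factor, the lemma follows.
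\end{proof}

\begin{proof}[Proof of Theorem \ref{Cthm}]
By Lemma \ref{split}, $\sigma\cong\sigma^R\otimes\sigma'$, where $\sigma'$ is the restriction of $\sigma$ to $R_1'\cap B$. Since $R\ot R\cong R$, we have $\sigma^R\otimes\sigma^R\cong\sigma^R$. Therefore $\sigma\cong\sigma\otimes\sigma^R$, and the latter is the Bernoulli action with base $P\ot R$.
\end{proof}

\begin{remark}\label{nonsplit}
The homomorphism $\pi$ in Theorem \ref{A} need not split. Let $\G=\Z^2$ and let $\Psi$ be the wreath product of an amenable icc group with the Heisenberg group. The natural surjection $\Psi\to\G$ does not split, and its kernel is amenable and relatively icc. By Ocneanu's theorem \cite{Oc85}, the associated cocycle action of $\G$ on $R$ is cocycle conjugate to $\sigma^R$. Put $\La=H^{(\G)}\rtimes\Psi$. Theorem \ref{Cthm} then gives an isomorphism $L(\La)\cong L(H\wr\G)$ for which $\pi$ is the composition $\La\to\Psi\to\G$.
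\end{remark}

\end{document}
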